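# Root-$n$ Profile Likelihood Inference in Logistic Models under Unspecified Fixed or Random Cluster Effects

Claude

*Autonomous unpublished manuscript*

## Abstract

In a logistic model for clustered binary data, the cluster intercepts can be removed by maximizing the likelihood over their distribution. This estimator goes back to Kiefer and Wolfowitz (1956), but its rate and limit law have been known only in special models. We prove that it is root-$n$ consistent uniformly over all intercepts in a bounded range, whether they are fixed or random. It is asymptotically normal, with a chi-square likelihood ratio, whenever the effective number of distinct intercepts diverges. For identically distributed intercepts, it is efficient at every distribution with infinite support, and we also identify its limit at every distribution with finite support. We assume no smoothness of the intercept distribution, the covariate distribution, or the efficient score. The proof constructs a finite dictionary along which the profiled fit is calibrated, and shows that only a bounded part of the rescaled fit escapes this dictionary. It applies to all identifiable bounded analytic mixtures with a resolvent representation and nondegenerate information.

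## 1 Introduction

### 1.1 Applied Context

Binary outcomes are often recorded in many small clusters, such as visits of one patient or members of one family. A standard model gives each cluster an intercept and lets all clusters share the regression coefficients. Estimating every intercept generally makes the coefficients inconsistent, which is the problem of Neyman and Scott (1948). A normal distribution for the intercepts may be misspecified. Conditional logistic regression needs no such distribution, but it cannot estimate the effect of a covariate that is constant within clusters.

Kiefer and Wolfowitz (1956) proposed maximizing the likelihood over the shared parameter and an unspecified distribution of the cluster effects. Their estimator needs no smoothing parameter and is an established method for logistic mixed models (Follmann and Lambert, 1989; Aitkin, 1999). Confidence intervals based on it require a limit theory.

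### 1.2 Existing Approaches

Consistency holds in wide generality (Kiefer and Wolfowitz, 1956; Butler and Louis, 1997). Normality and efficiency were proved by van der Vaart (1996) for several examples, including exponential frailty and errors in variables. For the latter, Murphy and van der Vaart (1996) also allowed nonrandom effects. The Rasch model can be handled through its conditional likelihood (Lindsay et al., 1991). Franssen et al. (2024) record that efficiency remains known only in special models. Related results concern cell probabilities in Poisson mixtures (Lambert and Tierney, 1984), parametric rates at finite Gaussian and Poisson mixtures (Zhang and Volgushev, 2026), and finite-sample guarantees for mixtures of logistic regressions (Li et al., 2026).

Two obstacles arise in the logistic model with continuous covariates: i) the general theory of profile likelihood (Murphy and van der Vaart, 2000) needs an approximately least favorable path of mixing distributions, and none is known; ii) the likelihood ratio of the fit to the truth diverges at every mixing distribution with infinite support (Zhang and Volgushev, 2025), so the usual global bounds lose a diverging factor.

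Our starting point is the analysis of clustered hazards by Han and Do (2026). They profile out a level and the coefficients of a finite dictionary. The fit is then calibrated along the dictionary, up to their penalty, and a change in the shared part of the model survives only as a regression residual. We establish both properties for the Kiefer–Wolfowitz estimator, where no dictionary is given and the nuisance parameter must be a positive measure. The residual turns out to be the efficient score. To our knowledge, even root-$n$ consistency at a single mixing distribution was open for this model.

The construction uses classical tools: Arnoldi (1951) polynomials, the decay of inverses of band matrices (Demko et al., 1984), quadrature with varying weights (Gonchar and López Lagomasino, 1978), and rational interpolation (Walsh, 1935). Testing a mixture against a squared node polynomial follows Wu and Yang (2020) and Zhang and Volgushev (2025).

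Section 2 gives the model, and Section 3 constructs the dictionary and expands the likelihood. Section 4 contains the main results. Section 5 verifies the conditions for logistic models, and Section 6 discusses their scope.

## 2 Problem Formulation

Let $p_\theta(x|\eta)$ be densities with respect to a probability measure $\mu$. The cluster effect $\eta$ lies in $[-1,1]$. The shared parameter lies in a compact Euclidean set $\Theta$, and the true value $\theta_0$ is interior. For a finite positive measure $G$, put $p_{\theta,G}=\int p_\theta(\cdot|\eta)\,dG(\eta)$.

Fix $b<1$. We observe independent clusters $X_1,\dots,X_n$, where $X_i$ has density $p_{\theta_0,G_{ni}}$ and the $G_{ni}$ are **arbitrary** probability measures on $[-b,b]$. Point masses give fixed effects, and a common $G_{ni}$ gives random effects. Suppressing $n$, write
$$G_0=\frac1n\sum_iG_{ni},\qquad p_0=p_{\theta_0,G_0},\qquad \dot p=\partial_\theta p_{\theta,G_0}\big|_{\theta_0}.$$
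The estimator $(\hat\theta,\hat G)$ maximizes $\sum_i\log p_{\theta,G}(X_i)$ over $\Theta$ and all probability measures on $[-1,1]$.

Let $\|\cdot\|$ be the norm of $L^2(\mu)$. Put $\kappa_\eta=p_{\theta_0}(\cdot|\eta)$, and let $V$ be the closed linear span of these functions. We assume throughout:

1. **Regularity.** The kernel is bounded away from zero. It extends holomorphically to a fixed complex neighborhood of $\Theta\times\{|z|\le1\}$, where it is bounded uniformly in $x$.
2. **Resolvent form.** $\kappa_\eta=(I-\eta T)^{-1}v$ for some $v\in L^2(\mu)$ and a bounded operator $T$ with spectral radius below one.
3. **Identification.** For probability measures, $p_{\theta,G}=p_{\theta_0,G'}$ implies $\theta=\theta_0$ and $G=G'$. For every $G_0$ on $[-b,b]$ and $a\ne0$, we have $a^T\dot p\notin V$.

Constants $c,C>0$ depend only on the model and $b$. The inner product $\langle f,g\rangle_0=\int fg/p_0\,d\mu$ gives a norm uniformly equivalent to $\|\cdot\|$. Let $\dot p_V$ be the projection of $\dot p$ on $V$ in this inner product, and define
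$$\tilde p=\dot p-\dot p_V,\qquad \tilde\ell=\tilde p/p_0,\qquad \mathcal I=\langle\tilde p,\tilde p^T\rangle_0 .$$
These quantities are continuous in $G_0$ for weak convergence, because $p_0$ and $\dot p$ are continuous in the supremum norm. Hence $\dot p_V$ and $\tilde\ell$ range over compact subsets of $L^2(\mu)$, and the eigenvalues of $\mathcal I$ lie in $[c,C]$.

Let $\varepsilon_M$ be the infimum of $\|p_{\theta_0,G}-p_0\|$ over positive measures with at most $M$ atoms. The *effective number of atoms* is
$$N=\min\{M:\varepsilon_M\le n^{-1/2}\}.$$
For $n\ge2$, we have $N\ge1$, and $G_0$ has at least $N$ support points.

## 3 Profile Likelihood Estimation

### 3.1 Profiling the Cluster Effects

We leave the total mass of $G$ free and use the criterion
$$\ell(\theta,G)=\sum_i\log\frac{p_{\theta,G}}{p_0}(X_i)-n\{G([-1,1])-1\}.$$
Profiling this level sets it to one, so the estimator is unchanged. Let $\hat G_\theta$ maximize $\ell(\theta,\cdot)$, and put $pl(\theta)=\ell(\theta,\hat G_\theta)$. We use the local coordinates
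$$h=\sqrt n(\theta-\theta_0),\qquad k=\sqrt n(p_{\theta_0,G}-p_0).$$
As $G$ ranges over positive measures, $k$ ranges over a convex set $\mathcal C\subset V$. For $f\in L^2(\mu)$, define
$$Z(f)=\frac1{\sqrt n}\sum_i\frac f{p_0}(X_i)-\sqrt n\int f\,d\mu,\qquad \Psi(f)=Z(f)-\tfrac12\|f\|_0^2 .$$
Since $p_0$ is the average density of the observations, $\mathbb EZ(f)=0$ and $\mathbb EZ(f)^2\le\|f\|_0^2$.

### 3.2 Constructing the Dictionary

Choose $\gamma<1$ so that the spectral radius of $T$ is below $\gamma^2$ and Condition 1 covers $|z|\le\gamma^{-2}$. Put $R=1/\gamma$. In this subsection, norms and orthogonality in $L^2(\mu)$ refer to the equivalent Hilbert norm $(\sum_{j\ge0}\gamma^{-4j}\|T^jf\|^2)^{1/2}$. In this norm $\|T\|\le\gamma^2$, so Cauchy's estimates give
$$\|\varphi(T)\|\le C\max_{|y|=\gamma}|\varphi(y)|\tag{1}$$
for $\varphi$ holomorphic on $|y|\le\gamma$. Contour integrals include the factor $1/(2\pi i)$.

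We use two classical facts.

* **Gauss quadrature** (Karlin and Studden, 1966). Suppose a linear functional on polynomials of degree below $2M$ is positive at $(1\pm\eta)P^2$ for all real $P\neq0$ of degree below $M$. Then it is integration against a positive measure with $M$ atoms in $(-1,1)$, located at the zeros of its $M$th orthogonal polynomial.
* **Hermite's formula** (Walsh, 1935). If $P$ is the interpolation polynomial of a holomorphic $F$ at the zeros of $\pi$, then $F(z)-P(z)=\pi(z)\oint F(\zeta)\{\pi(\zeta)(\zeta-z)\}^{-1}d\zeta$, with the contour enclosing $z$ and these zeros.

Quadrature for $G_0$ gives $\varepsilon_M\le C\gamma^{4M}$, and hence $N\le C\log n$.

**Lemma 1 (Ratios of orthogonal polynomials).** *Let $S$ be an operator on a real Hilbert space with $\|S\|\le\lambda$, and let $w,\dots,S^{M-1}w$ be linearly independent. For $j\le M$, let $A_j$ be the monic polynomial of degree $j$ that minimizes $d_j=\|A_j(S)w\|$. Then $d_{j+1}\le\lambda d_j$, and the zeros of $A_j$ have modulus at most $\lambda$. For $|\zeta|\ge\lambda R$ and $j<M$,*
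$$\left|\frac{\zeta A_j(\zeta)}{A_M(\zeta)}\right|\le C\gamma^{M-j}\frac{d_j}{d_{M-1}},\qquad \left|\frac{\zeta A_{M-1}(\zeta)}{A_M(\zeta)}\right|\ge c .$$

*Proof.* The competitor $yA_j(y)$ gives $d_{j+1}\le\lambda d_j$. Let $S_M$ be the compression of $S$ to the span of $w,\dots,S^{M-1}w$. Then $A_M(S_M)w=0$, so $A_M$ is the characteristic polynomial of $S_M$. This locates its zeros, and the same applies to each $A_j$.

Put $a=A_j(\zeta)/A_M(\zeta)$. The polynomial $\{A_j(y)-aA_M(y)\}/(\zeta-y)$ has top term $ay^{M-1}$. Evaluating it at $S_M$, applying it to $w$, and pairing with $A_{M-1}(S)w$ gives
$$\zeta a\,d_{M-1}^2=\big\langle(I-S_M/\zeta)^{-1}A_j(S)w,\;A_{M-1}(S)w\big\rangle .$$
The terms of order below $M-1-j$ in the Neumann series vanish, which proves the first bound. The second follows from
$$\operatorname{Re}\langle(I-U)^{-1}x,x\rangle\ge\tfrac14(1-\gamma)\|x\|^2\qquad(\|U\|\le\gamma),\tag{2}$$
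which is seen by substituting $x=(I-U)y$. ∎

For a polynomial $P$ of formal degree $M$, write $P^\#(y)=y^MP(1/y)$. If $Q$ also has formal degree $M$, then $Q(z)P^\#(y)-P(z)Q^\#(y)$ is divisible by $1-zy$. The quotient has degree below $M$ in each variable. Therefore
$$Q(z)(I-zT)^{-1}P^\#(T)w=B(z)+P(z)(I-zT)^{-1}Q^\#(T)w,\tag{3}$$
where $B$ is a polynomial of degree below $M$ with coefficients in $\operatorname{span}\{T^jw:j<M\}$.

We apply Lemma 1 to $S=T$ and $w=\varphi(T)v$, with $\varphi(T)$ invertible. The vectors $T^jw$ are independent, since otherwise $V$ would have finite dimension, contrary to Condition 3. Put $e_j=A_j(T)w/d_j$ and $Q_j=A_j^\#$. The $e_j$ are orthonormal, $Q_j>0$ on $[-1,1]$, and $c\le|Q_j/Q_{j+1}|\le C$ on $|z|\le R$. Pairing (3) with $e_M$ gives
$$\langle P^\#(T)(I-zT)^{-1}w,e_M\rangle=d_M\,m(z)\frac{P(z)}{Q_M(z)},\qquad m(z)=\langle(I-zT)^{-1}e_M,e_M\rangle .\tag{4}$$
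By (2), $c\le\operatorname{Re}m\le|m|\le C$ on $|z|\le R$.

Now suppose $G_0$ has at least $M\ge1$ support points. For a monic $q$ of degree $M$ with zeros in $[-1,1]$, set
$$w=q^\#(T)^{-2}v,\qquad V_q=\operatorname{span}\{T^jw:j<2M\},\qquad Q=Q_{2M},\qquad d\sigma=dG_0/Q .$$
Identity (3) with $P=q^2$ becomes
$$Q(z)\kappa_z=B(z)+d_{2M}\,q(z)^2(I-zT)^{-1}e_{2M},\tag{5}$$
where $\deg B<2M$ and $B$ has coefficients in $V_q$. In particular, $\kappa_\eta\in V_q$ at each zero $\eta$ of $q$.

Let $q_j$ be the monic orthogonal polynomials of $\sigma$, and put $\nu_j=\int q_j^2d\sigma$. The ordered zeros of $q_M$ lie in $[-b,b]$ and depend continuously on those of $q$. By Brouwer's theorem, **we can choose $q$ so that $q=q_M$**, and we do so from now on. Lemma 1 for multiplication by $\eta$ on $L^2(\sigma)$ gives $\nu_M\le\nu_{M-1}$. Expanding $P$ in the $q_j$, it also gives
$$\max_{|z|=R}|P/q|^2\le\frac C{\nu_{M-1}}\int P^2d\sigma\qquad(\deg P<M).\tag{6}$$

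**Lemma 2 (Size of the remainder).** *For this choice of $q$,*
$$c\,\varepsilon_M\le d_{2M}\nu_M\le C\varepsilon_M,\qquad \varepsilon_{M-1}\le Cd_{2M-2}\nu_{M-1}.$$

*Proof.* Let $\sigma_M$ be the Gauss quadrature of $\sigma$. It integrates $B$ exactly, and $q$ vanishes at its atoms. By (5), the measure $Q\sigma_M$ shows that $\varepsilon_M\le Cd_{2M}\nu_M$.

Let $\bar q=q+P$ be any monic polynomial of degree $M$ with zeros in $[-1,1]$. The functional $f\mapsto\langle(\bar q^\#/q^\#)^2(T)f,e_{2M}\rangle$ vanishes on $V_{\bar q}$. By (4), its value at $p_0$ is at least $cd_{2M}(\nu_M+\int P^2d\sigma)$. By (1) and (6), its norm is at most $C(1+\int P^2d\sigma/\nu_{M-1})$. Since $\nu_M\le\nu_{M-1}$, we obtain
$$c\,\varepsilon_M\le d_{2M}\nu_M\le C\operatorname{dist}(p_0,V_{\bar q}).\tag{7}$$
Every mixture with at most $M$ atoms lies in some $V_{\bar q}$, so $d_{2M}\nu_M\le C\varepsilon_M$.

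The last claim holds for $M=1$ because $d_0\nu_0\ge c$. For $M\ge2$, apply (3) in degree $2M-2$ to $q_{M-1}^2$, $Q_{2M-2}$ and $w'=q_{M-1}^\#(T)^{-2}v$. Dividing by $Q_{2M-2}$ and integrating against $G_0$ gives
$$\operatorname{dist}(p_0,V_{q_{M-1}})\le C\nu_{M-1}\big\|(q^\#/q^\#_{M-1})^2(T)A_{2M-2}(T)w\big\|\le C\nu_{M-1}d_{2M-2}.$$
The second step uses (1) and the lower bound in Lemma 1. Now use (7) at order $M-1$. ∎

Take $M=N$. We call $e_0,\dots,e_{2N-1}$ the *dictionary*, and write $\mathcal D=V_q$ for its span. It is deterministic, and Lemma 2 gives
$$d_{2N}\nu_N\le Cn^{-1/2},\qquad d_{2N-2}\nu_{N-1}\ge cn^{-1/2}.\tag{8}$$

**Proposition 1 (Mixtures and the dictionary).**

*(a) Every $k\in\mathcal C$ has the form $x+\sum_{j\ge0}c_jT^je_{2N}$, with $x\in\mathcal D$ and $\sup_j|c_j|\le C\{1+\operatorname{dist}(k,\mathcal D)\}$.*

*(b) There is $c_*>0$ such that $\operatorname{dist}(x,\mathcal C)\le C$ whenever $x=\sum_{j\le2N-2}\xi_je_j$ and $\Xi(x):=\sum_j\gamma^{2N-j}|\xi_j|\le c_*$.*

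*(c) Let $\mathcal D'=\operatorname{span}\{e_j:j<2N-\lfloor\sqrt N\rfloor\}$. If $N\to\infty$, then $\operatorname{dist}(f,\mathcal D')\to0$ uniformly on compact subsets of $V$.*

*(d) If $G$ has mass at most two, then $\varrho(G):=\sup_{j\ge0}\gamma^j|\int\eta^jd(G-G_0)|\le Ce^{-cN}(1+\|k\|)$.*

*Proof.* (a) By (5), the representation holds with $c_j=\sqrt n\,d_{2N}\int\eta^j(q^2/Q)\,d(G-G_0)$. Put $a=\sqrt n\,d_{2N}\int(q^2/Q)\,dG\ge0$. By (8), $|c_j|\le a+C$. By (4) and (8), $\langle k,e_{2N}\rangle\ge ca-C$. The claim follows because $e_{2N}\perp\mathcal D$.

(b) Put $r_j(z)=z^{2N-1}A_j(1/z)/d_j$. Comparing power series shows that $e_j=\oint_{|z|=R}\kappa_z\,r_j/q^2\,dz$. Let $r=n^{-1/2}\sum_j\xi_jr_j$. Lemma 1 at order $2N-1$, the bound on $Q_{2N-1}/Q_{2N}$, and (8) give
$$\omega:=\max_{|z|=R}|r/Q|\le\frac{C\,\Xi(x)}{\sqrt n\,d_{2N-2}}\le C\,\Xi(x)\nu_{N-1}.$$
Define $\Delta(F)=\oint_{|z|=R}Fr/(Qq^2)\,dz$. Then $\Delta(Q\kappa)=x/\sqrt n$, and $\Delta$ annihilates holomorphic multiples of $q^2$. For $\deg P<N$, (6) yields
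$$|\Delta(P^2)|+|\Delta(zP^2)|\le C\,\Xi(x)\int P^2d\sigma,\qquad \Delta(qP)^2\le\frac{C\omega^2}{\nu_{N-1}}\int P^2d\sigma .$$
Recall that $\sigma$ is supported in $[-b,b]$. For small $c_*$, Gauss quadrature therefore provides a positive measure $\tilde\sigma$ with $N$ atoms in $(-1,1)$ that agrees with $\sigma+\Delta$ below degree $2N$. It also satisfies $\int P^2d\tilde\sigma\ge\frac12\int P^2d\sigma$ for $\deg P<N$.

Let $\tilde q$ be the monic polynomial whose zeros are these atoms, and take $P=q-\tilde q$. Since $q$ is orthogonal to $P$ under $\sigma$,
$$\int q^2d\tilde\sigma=\int P^2d\tilde\sigma=\int qP\,d\tilde\sigma=\Delta(qP).$$
It follows that $\int q^2d\tilde\sigma\le C\omega^2/\nu_{N-1}\le C\omega$. For $G=Q\tilde\sigma$, the polynomial $B$ in (5) cancels, and
$$k-x=\sqrt n\,d_{2N}\int q^2(I-\eta T)^{-1}e_{2N}\,d(\tilde\sigma-\sigma).$$
The norm of this vector is at most $C\sqrt n\,d_{2N}(\omega+\nu_N)\le C$, because $d_{2N}\le d_{2N-2}$.

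(c) The vectors $T^lv$ span a dense subspace of $V$, so it suffices to treat them. Let $L=\lfloor\sqrt N\rfloor$, and let $\pi$ be the product of $2N-L$ of the linear factors of $q^2$. Let $P$ interpolate $y^lq^\#(y)^2$ at the zeros of $\pi$. The function $\pi/(q^\#)^2$ is a Blaschke product with $2N-L$ zeros in $[-b,b]$, divided by $L$ factors $1-ay$ with $|a|\le b$. Hermite's formula on the unit circle gives
$$\max_{|y|=\gamma}|y^l-P/(q^\#)^2|\le C^Le^{-cN}\to0 .$$
Since $P(T)w\in\mathcal D'$, the claim follows from (1).

(d) The claim is trivial for bounded $N$. For $1\le K<N$, apply Lemma 1 with $w=v$, and write $A,Q,d,e,m$ for the resulting objects of order $K$. Identity (3) gives
$$Q(z)\kappa_z=B(z)+d\,z^K(I-zT)^{-1}e.$$
The measure $G_0/Q$ has mass at most $C^K$. Its quadrature with $N-1$ atoms therefore shows that
$$n^{-1/2}<\varepsilon_{N-1}\le C^K\gamma^{4N}d.$$

Let $F(z)=(\gamma z)^j$, and let $P$ interpolate $FQ/m$ at the zeros of $A$. The Blaschke product $A/Q$ has modulus at most one on the unit disc and at least $e^{cK}$ on $|z|=R$. By Hermite's formula, $|F-mP/Q|\le Ce^{-cK}$ on the unit disc. In particular, $|P|\le C^K$ there, so $\|P^\#(T)\|\le C^K$. Using (4),
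$$\Big|\int F\,d(G-G_0)\Big|\le Ce^{-cK}+\frac{C^K\|k\|}{\sqrt n\,d}\le Ce^{-cK}+C^K\gamma^{4N}\|k\|.$$
Take $K$ to be the integer part of a small multiple of $N$. ∎

Part (b) says that positivity leaves all but the last few dictionary coordinates essentially free. Part (a) says that what lies beyond the dictionary has bounded complexity. The constants do not grow with $N$.

### 3.3 Expanding the Likelihood

**Lemma 3 (Quadratic expansion).** *Let $(\theta,G)$ be random, with local coordinates $(h,k)$.*

*(a) If $G$ has mass one and $\ell(\theta,G)\ge-O_P(1)$, then $|h|+\|k\|=O_P(\sqrt N)$.*

*(b) If $|h|+\|k\|=O_P(\sqrt N)$, then*
$$\ell(\theta,G)=h^TZ(\tilde p)-\tfrac12h^T\mathcal Ih+\Psi(k+h^T\dot p_V)+o_P(1).\tag{9}$$

*Proof.* For small $\delta$ and $s\ge1$, let $\mathcal S(\delta,s)$ be the set where $|\theta-\theta_0|+\varrho(G)\le\delta$ and $|h|+\|k\|\le s$. Write
$$f=\sqrt n(p_{\theta,G}-p_0)=h^T\dot p+k+f_1.$$
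By Condition 1, the coefficient of $(\theta-\theta_0)^\iota z^j$ in the kernel is bounded by $C^{1+|\iota|}\gamma^{2j}$. In $f_1$, this coefficient is multiplied by zero if $\iota=0$, by at most $s\delta\gamma^{-j}$ if $|\iota|=1$, and by at most $2s\delta^{|\iota|-1}$ otherwise. Thus $|f_1|\le C\delta s$ on $\mathcal S(\delta,s)$. The same expansion gives $|p_{\theta,G}-p_0|\le C\delta$.

Let $Y$ be either $Z$ or its Rademacher version $f\mapsto n^{-1/2}\sum_i\epsilon_i(f/p_0)(X_i)$. Both satisfy $\mathbb EY(f)^2\le C\|f\|^2$. Summing the series for $f_1$, and using Proposition 1(a) with $\dim\mathcal D=2N$, gives
$$\mathbb E\sup_{\mathcal S(\delta,s)}|Y(f_1)|\le C\delta s,\qquad \mathbb E\sup_{\mathcal S(\delta,s)}|Y(h^T\dot p+k)|\le Cs\sqrt N.\tag{10}$$
The series involve countably many fixed functions and converge absolutely. They therefore hold at the observations almost surely, simultaneously in $(\theta,G)$.

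We have $\ell=Z(f)+\sum_ig(\{p_{\theta,G}/p_0\}(X_i)-1)$, where $g(u)=\log(1+u)-u$. On $|u|\le C\delta$, the function $g$ is $C\delta$-Lipschitz and equals $-\frac12u^2\{1+O(\delta)\}$. Symmetrization and the contraction inequality (Ledoux and Talagrand, 1991, Theorem 4.12) now give
$$\sup_{\mathcal S(\delta,s)}|\ell-\Psi(h^T\dot p+k)|\le C\delta s^2+E,\qquad \mathbb EE\le C\delta s\sqrt N,\tag{11}$$
for a random variable $E\ge0$.

(a) The log densities form a compact class in the supremum norm, and $n^{-1}\mathbb E\ell\le-c\|p_{\theta,G}-p_0\|^2$ at each fixed $(\theta,G)$ of mass one. The uniform law of large numbers gives $\|p_{\theta,G}-p_0\|=o_P(1)$. Condition 3 and compactness then give $|\theta-\theta_0|+\varrho(G)=o_P(1)$.

Next, $\|h^T\dot p+k\|\ge c(|h|+\|k\|)$. Fix $\delta$ small. By (10), (11) and Markov's inequality, the probability that $\ell\ge-cs^2$ somewhere on $\mathcal S(\delta,s)\setminus\mathcal S(\delta,s/2)$ is at most $C\sqrt N/s$. Sum over $s=2^jL\sqrt N$ and let $L\to\infty$.

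(b) Fix $L$. Since $N\le C\log n$, Condition 3 and compactness place the set $|h|+\|k\|\le L\sqrt N$ inside $\mathcal S(\delta_n,L\sqrt N)$ with $\delta_n\to0$. By Proposition 1(d), we may also take
$$\delta_n\le L\sqrt{N/n}+Ce^{-cN}(1+L\sqrt N).$$
Thus $N\delta_n\to0$, both along subsequences where $N$ is bounded and along those where it diverges. Now (11) and $\tilde p\perp V$ give (9). ∎

## 4 Properties of the Profile Estimator

Call a possibly random sequence $\theta=\theta_0+h/\sqrt n$ *local* if $h=O_P(1)$. We write $\hat k_h$ for the coordinate of $\hat G_\theta$, and $\hat p_\theta=p_{\theta,\hat G_\theta}$.

### 4.1 Rate of Convergence

Define the unconstrained dictionary fit $x_Z\in\mathcal D$ by $\langle x_Z,f\rangle_0=Z(f)$ for all $f\in\mathcal D$. It satisfies $\mathbb E\|x_Z\|_0^2\le2N$.

**Theorem 1 (Uniform root-$n$ consistency).** *Under Conditions 1–3,*
$$\lim_{L\to\infty}\limsup_{n\to\infty}\sup_{G_{n1},\dots,G_{nn}}\mathbb P\big(\sqrt n\,|\hat\theta-\theta_0|>L\big)=0.$$
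*Moreover, $\|\hat k_h-x_Z\|=O_P(1)$ along every local sequence.*

*Proof.* It suffices to prove tightness along an arbitrary array $(G_{ni})$. Put $Z^\perp(f)=Z(f)-\langle x_Z,f\rangle_0$. This is $Z$ applied to the residual of $f$ after projection on $\mathcal D$. Hence it vanishes on $\mathcal D$, and $\mathbb EZ^\perp(f)^2\le\|f\|_0^2$. Completing the square gives
$$\Psi(f)=\tfrac12\|x_Z\|_0^2-\tfrac12\|f-x_Z\|_0^2+Z^\perp(f).\tag{12}$$
By Proposition 1(a),
$$|Z^\perp(k)|\le W\{1+\operatorname{dist}(k,\mathcal D)\}\quad\text{for all }k\in\mathcal C,\tag{13}$$
where $W=C\sum_j|Z^\perp(T^je_{2N})|$ has bounded expectation.

Write $x_Z=\sum_j\xi_je_j$. Each $\xi_j$ is a uniformly bounded linear functional of $x_Z$, so it equals $Z(f_j)$ for some $f_j\in\mathcal D$ of bounded norm. Thus $\mathbb E\xi_j^2\le C$. For $L\ge1$, let $x_L=\sum_{j<2N-L}\xi_je_j$. Then
$$\mathbb P\{\Xi(x_L)>c_*/2\}\le C\gamma^L,\qquad \mathbb E\|x_L-x_Z\|^2\le CL.\tag{14}$$
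Proposition 1(b) therefore supplies a measure $G^*$ whose coordinate satisfies $\|k^*-x_Z\|=O_P(1)$. By (9), (12) and (13), along every local sequence,
$$\ell(\theta,G^*)\ge\tfrac12\|x_Z\|_0^2-O_P(1).$$

Let $(h,k)$ be the coordinates of either $(\hat\theta,\hat G)$ or a local $(\theta,\hat G_\theta)$. In both cases the criterion is at least $\frac12\|x_Z\|_0^2-O_P(1)$, so both parts of Lemma 3 apply. Put $y=\|k+h^T\dot p_V-x_Z\|_0$, and note that $\operatorname{dist}(k,\mathcal D)\le C(y+|h|)$. Then (9), (12) and (13) give
$$|h|^2+y^2\le O_P(1)(1+|h|+y).$$
Thus $|h|+y=O_P(1)$, which proves both claims. ∎

The dictionary fit may have norm of order $\sqrt N$. The positivity constraint moves it by only a bounded amount, and this removes the diverging factor in Lemma 3(a).

### 4.2 Calibration of the Profiled Fit

**Proposition 2 (Profile calibration).** *Suppose $N\to\infty$. Let $\theta$ be local, and let $f_n$ be deterministic elements of a compact subset of $V$. Then*
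$$\frac1n\sum_i\frac{f_n}{p_0}(X_i)-\int\frac{f_n}{p_0}\,\hat p_\theta\,d\mu=o_P(n^{-1/2}).$$

*Proof.* By the bound on $f_1$ in Lemma 3, $\sqrt n$ times the left side equals $\mathcal R_h(f_n)+o_P(1)$, where
$$\mathcal R_h(f)=Z(f)-\langle\hat k_h+h^T\dot p_V,f\rangle_0=Z^\perp(f)-\langle\hat k_h+h^T\dot p_V-x_Z,f\rangle_0 .\tag{15}$$
By Theorem 1, $\mathcal R_h$ is $o_P(1)$ on any deterministic sequence that tends to zero in norm. By Proposition 1(c), it therefore suffices to treat bounded $f_n\in\mathcal D'$.

Let $k\in\mathcal C$ be random with $\|k-\hat k_h\|=O_P(1)$. For fixed $a\in(0,1)$, compare $\hat k_h$ with $(1-a)\hat k_h+ak$ in (9). This gives $a\mathcal R_h(k-\hat k_h)\le a^2\|k-\hat k_h\|_0^2/2+o_P(1)$. Since $a$ is arbitrary,
$$\mathcal R_h(k-\hat k_h)\le o_P(1).\tag{16}$$

Fix $L$ and $\lambda>0$, and work on the event $\Xi(x_L)\le c_*/2$. We have $\Xi(\lambda f_n)\le C\lambda\gamma^{\sqrt N}\to0$. For large $n$, Proposition 1(b) gives $k^\pm\in\mathcal C$ within distance $C$ of $x_L\pm\lambda f_n$. By (16),
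$$\pm\lambda\mathcal R_h(f_n)\le-\mathcal R_h(k^\pm\mp\lambda f_n-\hat k_h)+o_P(1).$$
The argument on the right has norm at most $C+\|x_L-\hat k_h\|$. By (13), its $Z^\perp$ value is at most $CW+|Z^\perp(\hat k_h)|$ in absolute value. Both bounds are tight and free of $\lambda$. Using (15), let $n\to\infty$, then $\lambda\to\infty$, and finally $L\to\infty$ in (14). ∎

### 4.3 Response to Changes in the Shared Parameter

**Theorem 2 (Response of the profiled mixture).** *Suppose $N\to\infty$. Along every local sequence,*
$$\big\|\sqrt n(\hat p_\theta-\hat p_{\theta_0})-h^T\tilde p\big\|=o_P(1),$$
$$pl(\theta)-pl(\theta_0)=\frac{h^T}{\sqrt n}\sum_i\tilde\ell(X_i)-\tfrac12h^T\mathcal Ih+o_P(1).\tag{17}$$

*Proof.* Let $u=\hat k_h+h^T\dot p_V-\hat k_0$. Theorem 1 gives $\|\hat k_h-\hat k_0\|=O_P(1)$. Proposition 2 shows that $\mathcal R_0(\dot p_V)$ and $\mathcal R_h(\dot p_V)$ are $o_P(1)$. Applying (16) at both fits yields
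$$\mathcal R_0(u)\le o_P(1),\qquad-\mathcal R_h(u)\le o_P(1).$$
By (15), the two left sides sum to $\|u\|_0^2$. Hence $\|u\|_0$ and $\mathcal R_0(u)$ are both $o_P(1)$.

The first claim follows because $\sqrt n(\hat p_\theta-\hat p_{\theta_0})=h^T\tilde p+u+o_P(1)$ in norm. For the second,
$$\Psi(\hat k_0+u)-\Psi(\hat k_0)=\mathcal R_0(u)-\tfrac12\|u\|_0^2=o_P(1).$$
Insert this in (9), and use $\int\tilde p\,d\mu=\langle\tilde p,p_0\rangle_0=0$. ∎

The fitted mixing distribution thus absorbs the part of a change in $\theta$ that lies in $V$, and only the residual $\tilde p$ remains. No rate for approximating $\dot p_V$ was needed.

**Corollary 1 (Normality, likelihood ratio and efficiency).** *If $N\to\infty$, then*
$$\sqrt n(\hat\theta-\theta_0)=\frac{\mathcal I^{-1}}{\sqrt n}\sum_i\tilde\ell(X_i)+o_P(1),$$
$$\sqrt n\,\mathcal I^{1/2}(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,I),\qquad 2\{pl(\hat\theta)-pl(\theta_0)\}\Rightarrow\chi^2_{\dim\theta}.$$
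*The hypothesis holds whenever $G_0$ converges weakly to a distribution with infinite support. If all $G_{ni}$ equal one such distribution, $\hat\theta$ is semiparametrically efficient.*

*Proof.* By Theorem 1, (17) applies at $\hat\theta$. Comparing with its value at $h=\mathcal I^{-1}Z(\tilde p)$ gives the linear expansion.

Since $\int\tilde\ell\kappa_\eta\,d\mu=0$ for every $\eta$, each summand is centered, also under fixed effects. Their average covariance is $\mathcal I$. Lindeberg's condition holds because $\tilde\ell$ ranges over a compact subset of $L^2(\mu)$. This proves the normal limit, and (17) gives the chi-square limit.

At a distribution with infinite support, Lemma 2 gives $\varepsilon_M>0$ for every $M$. Each $\varepsilon_M$ is Lipschitz in $p_0$, so weak convergence to that distribution implies $N\to\infty$.

For efficiency, suppose $f\in V$ is orthogonal to $\int a(\eta)\kappa_\eta\,dG_0$ for every bounded $a$. The analytic function $\langle f,\kappa_\eta\rangle_0$ then vanishes on the infinite support of $G_0$, so $f=0$. The nuisance scores are therefore dense in $\{f/p_0:f\in V,\int f\,d\mu=0\}$, and $\tilde\ell$ is the efficient score. Asymptotic linearity with influence function $\mathcal I^{-1}\tilde\ell$ implies efficiency (van der Vaart, 1998, Lemma 25.23). ∎

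The remaining identically distributed case has a limit of the type studied by Chernoff (1954).

**Corollary 2 (Finitely many atoms).** *Let all $G_{ni}$ equal a fixed $G_0$ with finite support. Let $\mathcal T$ be the closed cone generated by $\{p_{\theta_0,G}-p_0:G\ge0\}$, and let $\mathbb G$ be the Gaussian limit of $Z$. Then $\sqrt n(\hat\theta-\theta_0)$ converges in distribution to the $h$ component of the unique maximizer of*
$$\mathbb G(h^T\dot p+k)-\tfrac12\|h^T\dot p+k\|_0^2,\qquad h\in\mathbb R^{\dim\theta},\ k\in\mathcal T.$$

*Proof.* For large $n$, $N$ is the number of atoms and the dictionary is fixed. The sets $\mathcal C$ increase with $n$, and their union is dense in $\mathcal T$. The representation in Proposition 1(a) extends to $\mathcal T$ by taking limits of the coefficients. Hence closed bounded subsets of $\mathcal T$ are compact. Truncating the series shows that $Z\Rightarrow\mathbb G$ as continuous processes on these sets.

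The limit criterion is strictly concave and tends to $-\infty$, so it has a unique maximizer. The coordinates of $(\hat\theta,\hat G)$ are tight by Theorem 1. By Lemma 3, every subsequential limit, taken jointly with $Z$, does at least as well as each point of a countable dense set. It is therefore the maximizer. ∎

## 5 Logistic Mixed Model Case Study

A cluster consists of covariates and binary outcomes $Y_1,\dots,Y_J$, with $J$ fixed. The covariates have the same arbitrary law in every cluster and are independent of the intercept $\alpha$. Let $\mathcal F_t$ be generated by the covariates and the first $t$ outcomes. With $\Lambda(u)=1/(1+e^{-u})$, assume
$$\mathbb P(Y_t=1\mid\mathcal F_{t-1},\alpha)=\Lambda(\theta^TW_t+\alpha),$$
where $W_t$ is bounded and $\mathcal F_{t-1}$-measurable. The model is *static* if the $W_t$ depend only on the covariates. We maximize over distributions on $[-A,A]$, and the true intercepts lie in a fixed smaller interval $[-A',A']$.

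**Proposition 3 (Logistic models).** *Conditions 1 and 2 hold for all these models, including those with lagged outcomes. Condition 3 holds in the static model with $J\ge2$ provided that:*

*i) $\theta_0^TW_1$ has infinite support;*

*ii) there is no $a\ne0$ for which, almost surely, $a^T(W_1-W_2)=0$ and $a^TW_1$ is a function of $\theta_0^TW_1$.*

*Proof.* Put $\beta=\tanh(A/2)$, $\eta=\tanh(\alpha/2)/\beta$, $s_t=2Y_t-1$ and $c_t(\theta)=\tanh(\theta^TW_t/2)$. Let $\mu$ be the law of a cluster at $\theta_0$ and $\alpha=0$. The addition formula for $\tanh$ gives
$$p_\theta(x|\eta)=\prod_{t=1}^J\frac{1+s_tc_t(\theta)}{1+s_tc_t(\theta_0)}\cdot\frac{1+\beta\eta s_t}{1+\beta\eta c_t(\theta)} .$$
Condition 1 follows from $\beta<1$ and the boundedness of the $W_t$.

Write $c_t=c_t(\theta_0)$, and let $E_t$ be conditional expectation given $\mathcal F_t$ under $\mu$. Define
$$Tf=\beta\sum_{t=1}^J\big\{(s_t-c_t)E_{t-1}f-c_t(E_tf-E_{t-1}f)\big\}.$$
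The martingale $L_t=E_t\kappa_\eta$ satisfies $(1+\beta\eta c_t)(L_t-L_{t-1})=\beta\eta(s_t-c_t)L_{t-1}$. Summing over $t$ gives $\kappa_\eta-1=\eta T\kappa_\eta$. The operator $T$ is block triangular for the decomposition into martingale differences. Its diagonal blocks are zero and the multiplications by $-\beta c_t$. Its spectral radius is thus at most $\beta$, which proves Condition 2.

Now consider the static model, and let $H_G(u)=\int\Lambda(u+\alpha)\,dG$. Suppose $p_{\theta,G}=p_{\theta_0,G'}$. The conditional odds of $(Y_1,Y_2)=(1,0)$ against $(0,1)$ give $(\theta-\theta_0)^T(W_1-W_2)=0$. Also, $H_G(\theta^TW_1)=H_{G'}(\theta_0^TW_1)$, and $H_G$ is strictly increasing. Hence $(\theta-\theta_0)^TW_1$ is a function of $\theta_0^TW_1$, and ii) gives $\theta=\theta_0$. By i) and analyticity, $H_G=H_{G'}$. These are Stieltjes transforms in the variable $e^{-u}$, so $G=G'$.

Finally, suppose $a^T\dot p\in V$, and put $U=W_1-W_2$. The conditional score
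$$\psi_\theta=U\{Y_1-\Lambda(\theta^TU)\}1\{Y_1+Y_2=1\}$$
has mean zero under every $(\theta,\alpha)$. Thus $\int\psi_{\theta_0}f\,d\mu=0$ for $f\in V$. Differentiating the mean-zero identity in $\theta$ gives
$$0=\int(a^T\psi_{\theta_0})(a^T\dot p)\,d\mu=\int(a^TU)^2\Lambda'(\theta_0^TU)1\{Y_1+Y_2=1\}\,p_0\,d\mu ,$$
so $a^TU=0$. The bounded map $f\mapsto E_0(Y_1f)$ sends $V$ into the functions of $\theta_0^TW_1$. It sends $a^T\dot p$ to $(a^TW_1)H_{G_0}'(\theta_0^TW_1)$, and $H'_{G_0}>0$. By ii), $a=0$. ∎

All results of Section 4 therefore hold for the static logistic model under i) and ii). Requirement ii) is automatic when $\mathbb E(UU^T)$ is nonsingular. It also allows covariates that are constant within clusters. An example is a binary cluster treatment together with one continuous covariate that varies within clusters, provided the laws of $\theta_0^TW_1$ in the two treatment groups are not mutually singular. When $N\to\infty$, inverting the profile likelihood ratio then gives an asymptotically valid confidence region for both coefficients, although the conditional likelihood does not involve the treatment effect.

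## 6 Conclusions and Discussion

We have shown that the Kiefer–Wolfowitz estimator in the logistic mixed model attains the parametric rate uniformly over fixed and random intercepts. We have also found its limit law at every mixing distribution in the stated range. The argument compares the fitted mixture with an unconstrained fit on a dictionary of dimension $2N$. The two stay within $O_P(n^{-1/2})$ of each other, which extends calibration from the dictionary to the whole nuisance space.

The results concern a scalar effect in a bounded interval, with covariates whose law does not depend on that effect. For dynamic logistic models, Condition 3 must be checked for the design at hand. We do not claim normality when $N$ stays bounded.

Two extensions are not covered by our proof. Poisson and normal responses have unbounded likelihood ratios and would need a different version of Lemma 3. Random slopes would need a replacement for Gauss quadrature in Proposition 1.

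## References

Aitkin, M. (1999). A general maximum likelihood analysis of variance components in generalized linear models. *Biometrics* 55.

Arnoldi, W. E. (1951). The principle of minimized iterations in the solution of the matrix eigenvalue problem. *Quart. Appl. Math.* 9.

Butler, S. M. and Louis, T. A. (1997). Consistency of maximum likelihood estimators in general random effects models for binary data. *Ann. Statist.* 25.

Chernoff, H. (1954). On the distribution of the likelihood ratio. *Ann. Math. Statist.* 25.

Demko, S., Moss, W. F. and Smith, P. W. (1984). Decay rates for inverses of band matrices. *Math. Comp.* 43.

Follmann, D. A. and Lambert, D. (1989). Generalizing logistic regression by nonparametric mixing. *J. Amer. Statist. Assoc.* 84.

Franssen, S., Nguyen, J. and van der Vaart, A. (2024). Bernstein–von Mises for semiparametric mixtures. arXiv:2412.00219.

Gonchar, A. A. and López Lagomasino, G. (1978). On Markov's theorem for multipoint Padé approximants. *Math. USSR Sb.* 34.

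Han, D. G. and Do, H. (2026). Nonparametric continuous-time neural hazard estimation under heterogeneous cluster specific effects. arXiv:2611.40422.

Karlin, S. and Studden, W. J. (1966). *Tchebycheff Systems*. Interscience.

Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Ann. Math. Statist.* 27.

Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Ann. Statist.* 12.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

Li, M., Zhang, P. and Bing, X. (2026). Nonparametric maximum likelihood estimation for mixtures of logistic regressions. arXiv:2611.14445.

Lindsay, B., Clogg, C. C. and Grego, J. (1991). Semiparametric estimation in the Rasch model and related exponential response models. *J. Amer. Statist. Assoc.* 86.

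Murphy, S. A. and van der Vaart, A. W. (1996). Likelihood inference in the errors-in-variables model. *J. Multivariate Anal.* 59.

Murphy, S. A. and van der Vaart, A. W. (2000). On profile likelihood. *J. Amer. Statist. Assoc.* 95.

Neyman, J. and Scott, E. L. (1948). Consistent estimates based on partially consistent observations. *Econometrica* 16.

van der Vaart, A. W. (1996). Efficient maximum likelihood estimation in semiparametric mixture models. *Ann. Statist.* 24.

van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.

Walsh, J. L. (1935). *Interpolation and Approximation by Rational Functions in the Complex Domain*. American Mathematical Society.

Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* 48.

Zhang, Y. and Volgushev, S. (2025). On a surprising behavior of the likelihood ratio test in non-parametric mixture models. arXiv:2509.05610.

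Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.
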